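\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\db}{\overline\partial}
\newcommand{\pd}{\partial}
\newcommand{\ov}{\overline}
\newcommand{\cc}{\mathbf C}
\newcommand{\rr}{\mathbf R}
\newcommand{\E}{\mathscr E}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\RE}{\operatorname{Re}}

\title[Sharp $\db$ homotopy formulas on $a_q$ domains]{On sharp $\overline\partial$ homotopy formulas on $a_q$ domains with $C^2$ boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On an $a_q$ domain with $C^2$ boundary in a complex manifold of dimension $n$, we construct a homotopy formula for $(0,q)$ forms, with a remainder of finite rank, whose operators gain $1/2$ derivative in the H\"older--Zygmund and Sobolev spaces of every real order. For $q<n$ we show that the condition $a_q$ is necessary for such a formula and that no larger gain is possible. The same construction solves the $\db$-equation in all $L^2$ Sobolev spaces, and in $C^\infty(\ov D)$, on every bounded pseudoconvex domain $D$ with Lipschitz boundary.
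\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complex manifold of dimension $n$ and let $V$ be a holomorphic vector bundle on $X$. A domain $D\Subset X$ with $C^2$ boundary satisfies the \emph{condition $a_q$} if at each boundary point its Levi form has at least $n-q$ positive or at least $q+1$ negative eigenvalues. We ask how regular a solution of $\db u=f$ can be on $\ov D$ when nothing more is assumed about $\pd D$. For $s\in\rr$ and $1<p<\infty$, let $\Lambda^s(D)$ and $H^{s,p}(D)$ be the H\"older--Zygmund and Sobolev spaces recalled in Section~\ref{sec2}, and put $H^s=H^{s,2}$. The symbol $A^s$ stands for either of the scales $\Lambda^s$, $H^{s,p}$. Let $\E_q$ be the space of $V$-valued $(0,q)$ currents on $D$ that extend to currents on $X$. It contains all these spaces of $(0,q)$ forms.

We prove three theorems.

\begin{thm}\label{main}
Let $1\le q\le n$ and let $D\Subset X$ be a domain with $C^2$ boundary satisfying the condition $a_q$. There exist linear operators $H_k\colon\E_k\to\E_{k-1}$, $k=q,q+1$, and a projection $\Pi$ of $\E_q$ onto a finite dimensional space of $\db$-closed forms in $C^\infty_{(0,q)}(\ov D,V)$, such that
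\begin{equation}\label{hf}
f=\db H_qf+H_{q+1}\db f+\Pi f,\qquad f\in\E_q,
\end{equation}
and the following hold.
\begin{itemize}
\item[$(a)$] For all $s\in\rr$, $1<p<\infty$ and $k=q,q+1$, the operators
$$H_k\colon\Lambda^s(D)\to\Lambda^{s+1/2}(D),\qquad H_k\colon H^{s,p}(D)\to H^{s+1/2,p}(D)$$
are bounded, and $\Pi$ is bounded from each of these spaces into every other.
\item[$(b)$] A $\db$-closed $f\in\E_q$ satisfies $\Pi f=0$ if and only if $f=\db u$ for some current $u$ on $D$. In particular, $\Pi=0$ when $H^{0,q}_{\db}(D,V)=0$.
\end{itemize}
\end{thm}

Thus if $f\in\Lambda^s(D)$ has an $L^2_{loc}$ solution, then $H_qf$ is a solution in $\Lambda^{s+1/2}(D)$. The same operator maps $L^\infty(D)\subset\Lambda^0(D)$ into $C^{1/2}(\ov D)$ and preserves $C^\infty(\ov D)$. Neither the exponent nor the hypothesis on the Levi form can be improved:

\begin{thm}\label{sharp}
Let $1\le q\le n-1$ and $V\neq0$, and let $D\Subset X$ have nonempty $C^2$ boundary. Suppose that for one of the scales $A^s$, one $s\in\rr$ and some $\sigma\ge1/2$, there are bounded linear operators $T,S,K\colon A^s(D)\to A^{s+\sigma}(D)$ such that
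$$f=\db Tf+S\db f+Kf,\qquad f\in C^\infty_{(0,q)}(\ov D,V).$$
Then $\sigma=1/2$ and $D$ satisfies the condition $a_q$.
\end{thm}

If no gain is requested, our construction also applies to weakly pseudoconvex domains, even without a Levi form.

\begin{thm}\label{lip}
Let $q\geq1$ and let $D$ be a relatively compact Stein domain with Lipschitz boundary in a Stein manifold $X$. For each $s\in\rr$ there is a bounded linear $\db$-solution operator
$$H^s_{(0,q)}(D,V)\cap\ker\db\to H^s_{(0,q-1)}(D,V).$$
Every $\db$-closed $f\in C^\infty_{(0,q)}(\ov D,V)$ equals $\db u$ for some $u\in C^\infty_{(0,q-1)}(\ov D,V)$.
\end{thm}

\medskip
We compare these statements with earlier work, beginning with strictly pseudoconvex domains in $\cc^n$. The $C^{1/2}$ estimate is due to Henkin--Romanov \cite{HR}, and $C^{k+1/2}$ estimates for smooth boundaries to Siu \cite{Siu} and Lieb--Range \cite{LR}. For $C^2$ boundaries, Gong \cite{G19} obtained the gain of $1/2$ derivative in $\Lambda^s$ for $s>1$. Shi--Yao \cite{SY1} treated Sobolev spaces by means of Rychkov's extension operator \cite{Ry}, and Yao \cite{Yao} reached all real orders.

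On $a_q$ domains, the $L^2$ theory is due to H\"ormander \cite{Ho}, integral formulas are developed in Henkin--Leiterer \cite{HL}, and sharp estimates for $C^\infty$ boundaries were proved by Beals--Greiner--Stanton \cite{BGS}. The results closest to Theorem~\ref{main} are those of Gong and of Gong--Shi. Gong \cite{G} constructed a solution operator $\Lambda^s\to\Lambda^{s+1/2}$ for $s>1$ when $q=1$, when the Levi form has $n-q$ positive eigenvalues everywhere, or when $\pd D\in\Lambda^{s+5/2}$. For $q\ge2$ and a general $C^2$ boundary, his solutions lose $5/2$ derivatives and require $s$ to be large. Gong--Shi obtained homotopy formulas for $s>0$ on domains satisfying both $a_q$ and $a_{q+1}$ with $\Lambda^{s+5/2}$ concave boundary \cite{GS1}, and a decomposition \eqref{hf} on $a_q$ domains with $\Lambda^{s+3}$ boundary \cite{GS2}. In the introduction of \cite{GS1} they ask for a homotopy formula gaining $1/2$ derivative for all $s>0$ on $a_q$ domains with $C^2$ boundary. Theorem~\ref{main} answers this question. The papers \cite{G,GS1} also study the stability of their constants under perturbations of $D$; we do not address this for our global operators.

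For smooth boundaries Theorem~\ref{lip} goes back to Kohn \cite{Ko}. Harrington \cite{Ha} obtained $H^s$ solutions when $\pd D\in C^{k-1,1}$, $k\geq2$ and $0\le s<k-1/2$. The existence of solutions in $C^\infty(\ov D)$ on bounded pseudoconvex domains in $\cc^n$ with $C^2$ boundary is recorded as an open problem in \cite[Sect.~9]{G}. Theorem~\ref{lip} settles it.

\medskip
Let us describe the method. At a concave point the Leray map contains the gradient of the defining function $\rho$ at the output variable. Differentiating the solution therefore differentiates $\rho$, which is the source of the smoothness hypotheses above. We use Rychkov's reproducing formula $f=\sum\phi_j*\psi_j*f$ and put the solution operator \emph{between} the two convolutions:
$$u=\sum_j\phi_j*T^j(\psi_j*f).$$
Both convolutions commute with $\db$, and we are free to use a different operator $T^j$ for each $j$. We build $T^j$ from a regularization of $\rho$ at the scale $2^{-j/2}$. One kernel estimate then gives all orders $s$. Regularized boundaries also appear in the Nash--Moser argument of \cite{G}, but no iteration is needed here. For Theorem~\ref{lip} we take for $T^j$ a weighted $L^2$ solution operator and, following Kohn, let the weight be large.

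Section~\ref{sec2} sets up this construction on Lipschitz domains. The operators $T^j$ for $a_q$ domains are defined in Section~\ref{sec3} and estimated in Section~\ref{sec4}. Sections~\ref{sec5}, \ref{sec6} and \ref{sec7} prove the three theorems in turn.

\section{H\"older--Zygmund spaces and a reproducing formula}\label{sec2}

On $\cc^n$, let $\Lambda^s=B^s_{\infty,\infty}$ and let $H^{s,p}$ be the Bessel potential space; see \cite{Tr}. We put $p=\infty$ when $A^s=\Lambda^s$. On $X$ these spaces are defined through charts. On an open set they consist of restrictions and carry the quotient norm. If $D\Subset X$ is Lipschitz, then $\E_q=\bigcup_sH^s_{(0,q)}(D,V)$, while $C^\infty(\ov D)=\bigcap_sH^s(D)$ is dense in each $H^s(D)$. There is also one extension operator $E$ from $D$ to $X$ that is bounded on all $H^s$ \cite{Ry}.

A \emph{dyadic family} is a sequence $(\phi_j)_{j\ge0}$ of Schwartz functions such that $\phi_j(z)=2^{2nj}\phi(2^jz)$ for $j\ge1$, where all moments of $\phi$ vanish. For a sequence of functions, let $\|(g_j)\|_{[s]}$ be
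$$\sup_j2^{js}\|g_j\|_{L^\infty}\quad\text{if }A^s=\Lambda^s,\qquad
\Bigl\|\Bigl(\sum_j4^{js}|g_j|^2\Bigr)^{1/2}\Bigr\|_{L^p}\quad\text{if }A^s=H^{s,p}.$$
For every dyadic family and every $s\in\rr$ we have the standard estimates
\begin{equation}\label{LP}
\|(\phi_j*f)\|_{[s]}\le C\|f\|_{A^s},\qquad
\Bigl\|\sum_j\phi_j*g_j\Bigr\|_{A^s}\le C\|(g_j)\|_{[s]},
\end{equation}
where the series converges in the sense of distributions. They follow from the Fefferman--Stein maximal inequality and the bound $|\Delta_k\phi_j*g|\le C_L2^{-L|j-k|}\mathcal Mg$, valid for all $L$. Here $\Delta_k$ are the Littlewood--Paley projections and $\mathcal M$ is the maximal operator.

Write $B_r=\{z\in\cc^n\colon|z|<r\}$.

\begin{defn}
A \emph{cone chart} at $\zeta_0\in\pd D$ consists of holomorphic coordinates centered at $\zeta_0$ and a holomorphic frame of $V$, both defined near $\ov B_r$, a Lipschitz function $\rho$ on $\cc^n$ with $\rho(0)=0$, and a real basis $v_1,\dots,v_{2n}$ of $\cc^n$. We require that $U:=\{\rho<0\}$ coincide with $D$ in $B_r$ and that
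\begin{equation}\label{cone}
\rho\Bigl(z+\sum t_iv_i\Bigr)\le\rho(z)-4\sum t_i,\qquad z\in\cc^n,\quad t_i\ge0.
\end{equation}
\end{defn}

Cone charts exist when $\pd D$ is Lipschitz, and $r$ can always be decreased. If $\pd D\in C^2$, we can take $\rho$ to agree near $0$ with a given defining function, by cutting off its nonlinear part near $0$. Put
$$\Gamma=\Bigl\{\sum t_iv_i\colon t_i\ge0\Bigr\},\quad\Gamma^*=\Bigl\{\sum t_iv_i\colon t_i\ge1\Bigr\},\quad U_j=\{\rho<-4\cdot2^{-j}\}.$$
Then $U+\Gamma\subset U$ and $U+2^{-j}\Gamma^*\subset U_j$. For $z\in U$ and $y\in\Gamma$, \eqref{cone} gives $c|y|\le-\rho(z+y)\le C|z+y|$. Hence
\begin{equation}\label{supp}
|z|+|y|\le C_0|z+y|,\qquad z\in U,\quad y\in\Gamma.
\end{equation}
We set $r_0=r/(2C_0)$.

The next lemma is Rychkov's construction \cite[Thm.~4.1]{Ry}, together with antiderivatives of the kind introduced by Shi--Yao \cite{SY2}; see also \cite{Yao}.

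\begin{lemma}\label{rep}
There are dyadic families $(\phi_j)$, $(\psi_j)$ and, for $M\ge1$ and $1\le i\le2n$, dyadic families $(\phi^{i,M}_j)$, with $j$-th members supported in $-2^{-j}\Gamma^*$, such that $\sum_j\phi_j*\psi_j*f=f$ for all tempered distributions $f$ and
\begin{equation}\label{anti}
\phi_j=2^{-jM}\sum_i\pd_{v_i}^M\phi_j^{i,M},\qquad j\ge1.
\end{equation}
\end{lemma}

\begin{proof}
There is a Schwartz function $\mu$ on $\rr$, supported in $(-\infty,-1]$, with integral $1$ and all higher moments zero \cite[proof of Thm.~4.1]{Ry}. Let $\eta(\sum t_iv_i)=c\prod\mu(t_i)$, with $\int\eta=1$, and let $\eta_j=2^{2nj}\eta(2^j\cdot)$. With products understood as convolutions, put $\phi_0=\eta$, $\psi_0=2\eta-\eta^3$ and
$$\phi_j=\eta_j-\eta_{j-1},\qquad\psi_j=(\eta_j+\eta_{j-1})(2-\eta_j^2-\eta_{j-1}^2),\qquad j\ge1.$$
These are dyadic families, because $\hat\eta-1$ is flat at $0$. The partial sums $\sum_{j\le J}\phi_j\psi_j=2\eta_J^2-\eta_J^4$ form an approximate identity.

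By telescoping, $\eta-\eta_{-1}$ is a sum of $2n$ tensor products, the $i$-th of which has $\nu=\mu-\frac12\mu(\cdot/2)$ as its $i$-th factor. All moments of $\nu$ vanish. Its primitive $-\int_t^\infty\nu$ is therefore again a Schwartz function supported in $(-\infty,-1]$ with vanishing moments. Integrating $M$ times gives \eqref{anti}.
\end{proof}

Let $f$ be an extendible current on $U$ that vanishes outside $\ov B_{r_0}$. Then $f_j:=\psi_j*f$ is well defined on $U$ and smooth up to the boundary, and $\db f_j=\psi_j*\db f$. By \eqref{supp}, $f_j$ vanishes on $U\setminus\ov B_{r/2}$.

Suppose that we are given linear operators $T^j_q,T^j_{q+1}$, with square integrable values, such that
\begin{equation}\label{onescale}
F=\db T^j_qF+T^j_{q+1}\db F\quad\text{on }U_j\cap B_r
\end{equation}
for all $(0,q)$ forms $F\in C^\infty(\ov U)$ that vanish outside $\ov B_{r/2}$. For a smooth form $\gamma$ with compact support in $B_r$ and a $(0,k)$ current $f$ as above, $k=q,q+1$, define on $U$
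\begin{equation}\label{calT}
\mathcal T_k^\gamma f=\sum_{j\ge0}\phi_j*\bigl(1_{U_j}\,\gamma\wedge T_k^jf_j\bigr).
\end{equation}

We also use the Bochner--Martinelli--Koppelman operator $\mathcal B$ on $\cc^n$. It is a convolution with a kernel homogeneous of degree $1-2n$, and $F=\db\mathcal BF+\mathcal B\db F$ for compactly supported $F$; see \cite[Ch.~11]{CS}. Being a first derivative of the Newtonian potential, it locally gains one derivative in each $A^s$.

\begin{prop}\label{param}
Let $D\Subset X$ be Lipschitz. Suppose that each boundary point has a cone chart and operators satisfying \eqref{onescale}, and that the series \eqref{calT} converge on $U$ in the sense of currents. Then
\begin{equation}\label{approx}
f=\db Tf+S\db f+Kf,\qquad f\in\E_q.
\end{equation}
Each of $T,S,K$ is a finite sum of boundary terms $f\mapsto\alpha\wedge\mathcal T_k^\gamma(\beta\wedge f)$ and interior terms $f\mapsto\alpha\wedge\mathcal B(\beta\wedge f)$. The smooth forms $\alpha,\beta,\gamma$ do not depend on the $T^j_k$. In boundary terms, $\supp\beta\subset B_{r_0}$ and $\supp\alpha\subset B_r$. In interior terms, $\alpha$ and $\beta$ are supported in a coordinate ball inside $D$.
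\end{prop}

\begin{proof}
Let $\chi\in C_0^\infty(B_r)$ equal $1$ near $\ov B_{r/2}$. If $f$ vanishes outside $\ov B_{r_0}$, then by \eqref{onescale}
$$f_j=\chi f_j=\db(\chi T_q^jf_j)+\chi T^j_{q+1}\db f_j-\db\chi\wedge T^j_qf_j\quad\text{on }U_j.$$
For $z\in U$ the support of $\phi_j(z-\cdot)$ lies in $U_j$. We may thus convolve with $\phi_j$ and sum, obtaining
$$f=\db\mathcal T_q^\chi f+\mathcal T^\chi_{q+1}\db f-\mathcal T_q^{\db\chi}f\quad\text{on }U.$$
Multiply once more by $\chi$ and write $\chi\db\mathcal T^\chi_qf=\db(\chi\mathcal T^\chi_qf)-\db\chi\wedge\mathcal T^\chi_qf$. The resulting identity extends by zero to $D$. In an interior ball, multiply the formula for $\mathcal B$ by a cut-off function in the same way. Now take a partition of unity $\sum\chi_\nu=1$ near $\ov D$, subordinate to interior balls and to the balls $B_{r_0}$. Apply these identities to $\chi_\nu f$ and use $\db(\chi_\nu f)=\chi_\nu\db f+\db\chi_\nu\wedge f$.
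\end{proof}

\section{A local homotopy formula at one scale}\label{sec3}

Let $D$ be as in Theorem~\ref{main} and let $\zeta_0\in\pd D$. We call $\zeta_0$ \emph{convex} if the Levi form has $n-q$ positive eigenvalues there, and \emph{concave} otherwise. Below, the upper sign refers to the convex case and the lower sign to the concave case.

Replace a defining function $\rho$ by $\rho\pm C\rho^2$ with $C$ large. Its complex Hessian $\mathcal L$ at $\zeta_0$ is then positive definite on a subspace of dimension $n-q+1$ in the convex case, and negative definite on a subspace of dimension $q+2$ in the concave case. Choose coordinates $z=(z',z'')$ centered at $\zeta_0$ in which this subspace is $z''=0$. Thus $z''$ has $q-1$, respectively $n-q-2$, components. After a quadratic change of coordinates tangent to the identity, $\rho_{z_iz_k}(0)=0$ for all $i,k$. Fix $c,C_1>0$ with
$$\pm\mathcal L(w)+C_1|w''|^2\ge2c|w|^2.$$
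Take a cone chart for this $\rho$. Choose $r$ so small that on $B_{2r}$ we have $|\rho|<1$, and $\nabla\rho$, $\nabla^2\rho$ are close to their values at $0$.

Fix $j\geq0$ and write $\delta=2^{-j}$. \emph{All constants in this section and the next are independent of $j$.} Let $\rho_j$ be the convolution of $\rho$ with an even nonnegative mollifier of radius $\epsilon\delta^{1/2}$, where $\epsilon<r$ is small and fixed. On $B_r$, the derivatives $\nabla\rho_j$, $\nabla^2\rho_j$ are still close to $\nabla\rho(0)$, $\nabla^2\rho(0)$, and
\begin{equation}\label{rhoj}
|\rho_j-\rho|\le\delta/4,\qquad|\nabla^\ell\rho_j|\le C_\ell\delta^{1-\ell/2},\quad\ell\ge2.
\end{equation}
Let $\theta_j=\theta(\rho_j/\delta)$, where $\theta$ is smooth, equals $1$ on $(-\infty,-2]$ and vanishes on $[-1,\infty)$. On $B_r$, the function $\theta_j$ equals $1$ in $U_j$ and vanishes near the complement of $U$. Moreover $|\nabla\theta_j|\le C/\delta$, and $\db\theta_j$ is supported in
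$$\Sigma_j:=\{\zeta\in B_r\colon-2\delta\le\rho_j(\zeta)\le-\delta\}\subset\{\delta/2\le-\rho\le3\delta\}.$$
Each point belongs to at most three of the layers $\Sigma_j$.

Put $w=\zeta-z$ and $\pd\rho_j=(\pd\rho_j/\pd z_1,\dots,\pd\rho_j/\pd z_n)$. We use the Leray maps of \cite{HL,G}, with $\rho_j$ in place of $\rho$:
$$g^0=\ov w,\qquad g^1(z,\zeta)=\begin{cases}2\pd\rho_j(\zeta)+C_1(0,\ov w'')&\text{in the convex case},\\2\pd\rho_j(z)+C_1(0,\ov w'')&\text{in the concave case}.\end{cases}$$
Let $\Phi=g^1\cdot w$. Expand $\rho_j$ at $\zeta$ in the convex case and at $z$ in the concave case. For $z,\zeta\in B_r$, Taylor's formula gives
$$\RE\Phi\ge\rho_j(\zeta)-\rho_j(z)\pm\mathcal L(w)+C_1|w''|^2-c|w|^2\ge\rho_j(\zeta)-\rho_j(z)+c|w|^2.$$
If $z\in U_j\cap B_r$ and $\zeta\in\Sigma_j$, then $\rho_j(\zeta)-\rho_j(z)\ge|\rho(z)|/4\ge\delta$. Also $\Phi=2\pd\rho_j(a)\cdot w+O(|w|^2)$ for both $a=z$ and $a=\zeta$. For such $z,\zeta$ we conclude that
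\begin{equation}\label{Phi}
c'\bigl(\delta+|\rho(z)|+|\pd\rho_j(a)\cdot w|+|w|^2\bigr)\le|\Phi|\le C|w|,\qquad a=z,\zeta.
\end{equation}

With $\db$ acting on both variables, define
\begin{gather*}
\omega^\nu=\frac1{2\pi i}\frac{g^\nu\cdot d\zeta}{g^\nu\cdot w},\qquad\Omega^\nu=\omega^\nu\wedge(\db\omega^\nu)^{n-1},\qquad \nu=0,1,\\
\Omega^{01}=\omega^0\wedge\omega^1\wedge\sum_{a+b=n-2}(\db\omega^0)^a\wedge(\db\omega^1)^b.
\end{gather*}
A subscript $k$ will denote the component of type $(0,k)$ in $z$. The kernel of $\mathcal B$ on $(0,k)$ forms is $\Omega^0_{k-1}$, and Koppelman's lemma \cite[Ch.~11]{CS} states that
\begin{equation}\label{kop}
\db_\zeta\Omega^{01}_q+\db_z\Omega^{01}_{q-1}=\Omega^0_q-\Omega^1_q.
\end{equation}

\begin{prop}\label{local}
For a $(0,k)$ form $F$, $k=q,q+1$, put
$$T_k^jF=\mathcal B(\theta_jF)+L_k^jF,\qquad L^j_kF(z)=\varepsilon_k\int_{\Sigma_j}\Omega^{01}_{k-1}(z,\zeta)\wedge\db\theta_j(\zeta)\wedge F(\zeta).$$
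Then \eqref{onescale} holds for suitable signs $\varepsilon_k$, depending only on $n$ and $q$.
\end{prop}

\begin{proof}
We claim that $\Omega^1_q=0$. Indeed, $\Omega^1=(2\pi i\Phi)^{-n}g^1\cdot d\zeta\wedge(\db g^1\cdot d\zeta)^{n-1}$. In the convex case, $\db_zg^1$ involves only the $q-1$ differentials $d\ov z''$. In the concave case, $\db_\zeta g^1$ involves only the $n-q-2$ differentials $d\ov\zeta''$, whereas $\Omega^1_q$ has degree $n-q-1$ in $d\ov\zeta$. This proves the claim.

The form $\theta_jF$ is smooth and has compact support. Hence on $U_j\cap B_r$
$$F=\db\mathcal B(\theta_jF)+\mathcal B(\theta_j\db F)+\mathcal B(\db\theta_j\wedge F).$$
By \eqref{Phi}, we may use \eqref{kop} in the last term to replace $\Omega^0_q$ by $\db_z\Omega^{01}_{q-1}+\db_\zeta\Omega_q^{01}$. The first summand gives $\db L^j_qF$. In the second we integrate by parts. There is no boundary term, and $\db(\db\theta_j\wedge F)=-\db\theta_j\wedge\db F$, so we get $L^j_{q+1}\db F$.
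\end{proof}

Note that $L^j_k=0$ for $k\ge n$, so $n\ge2$ whenever $L_k^j$ has to be estimated. At concave points it is essential that $F$ vanish near $\pd B_r$; compare \cite[Prop.~0.7]{LL}.

\section{$\frac12$-gain estimates for the local operators}\label{sec4}

\begin{lemma}\label{kernel}
Let $\gamma$ be a smooth form with compact support in $B_r$. For $1\le p\le\infty$,
$$\bigl\|\delta^5\rho\,\nabla^6(\gamma\wedge L_k^jF)\bigr\|_{L^p(U_j)}\le C\delta^{1/2}\|F\|_{L^p(\Sigma_j)}.$$
\end{lemma}

\begin{proof}
Let $z\in U_j\cap B_r$ and $\zeta\in\Sigma_j$. Since $\omega^\nu\wedge\omega^\nu=0$, each coefficient of $\Omega^{01}$ is a finite sum of terms
$$\frac{\ov w_i\,P}{\Phi^b\,|w|^{2(n-b)}},\qquad1\le b\le n-1,$$
where $P$ is a polynomial in $g^1$ and its first derivatives. As $|\Phi|\ge c'|w|^2$, we have
$$|\Phi|^{-b}|w|^{1-2(n-b)}\le C|\Phi|^{-1}|w|^{3-2n}.$$
Put $\tau=(\delta|\Phi|)^{-1/2}$. For $\ell\ge1$, \eqref{rhoj} gives $|\nabla_z^\ell P|\le C\delta^{-\ell/2}$ and $|\nabla_z^\ell\Phi|\le C\delta^{(1-\ell)/2}$. Since $c'\delta\le|\Phi|\le C|w|\le C'$, it follows that
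$$|\nabla^\ell_zP|\le C\tau^\ell,\qquad|\nabla_z^\ell\Phi|\le C\tau^\ell|\Phi|,\qquad1+|w|^{-1}\le C\tau.$$
Thus each derivative in $z$ costs at most a factor $C\tau$, and
$$|\nabla_z^6(\gamma\wedge\Omega^{01})|\le C\delta^{-3}|\Phi|^{-4}|w|^{3-2n}.$$
Using $|\rho(z)|\le C|\Phi|$ and $|\db\theta_j|\le C/\delta$, we see that the operator in the lemma has a kernel bounded by $C\delta|\Phi|^{-3}|w|^{3-2n}$.

Fix one of the two variables and call it $a$. Choose unitary coordinates $w=(\hat w,w_n)$ in which $|\pd\rho_j(a)\cdot w|=|\pd\rho_j(a)||w_n|$. By \eqref{Phi}, the integral of the kernel in the other variable is at most
$$C\delta\int_{\cc^{n-1}}\int_{\cc}\frac{dV(w_n)\,dV(\hat w)}{(\delta+|w_n|+|\hat w|^2)^3|\hat w|^{2n-3}}=C'\delta\int_0^\infty\frac{dt}{\delta+t^2}=C''\delta^{1/2}.$$
Schur's test completes the proof.
\end{proof}

\begin{prop}\label{half}
Let $s\in\rr$ and let $f\in A^s(U)$ vanish outside $\ov B_{r_0}$. For the operators of Proposition~$\ref{local}$, the series \eqref{calT} converges on $U$ and
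$$\|\mathcal T_k^\gamma f\|_{A^{s+1/2}(U)}\le C\|f\|_{A^s(U)}.$$
\end{prop}

\begin{proof}
We may assume that $f$ has an extension of norm $1$. By \eqref{LP}, applied to $\psi_j$ and $2^{-j}\nabla\psi_j$,
\begin{equation}\label{fj}
\|(f_j)\|_{[s]}\le C,\qquad\|f_j\|_{L^p}+\delta\|\nabla f_j\|_{L^p}\le C\delta^s,
\end{equation}
where $\delta=2^{-j}$ as before. The term $j=0$ in \eqref{calT} vanishes, because $U_0\cap B_r=\emptyset$. For $j\ge1$ and $h$ smooth on $U_j$ with bounded support, \eqref{anti} gives
$$\phi_j*(1_{U_j}h)=\sum_i\phi_j^{i,M}*\bigl(1_{U_j}\delta^M\pd_{v_i}^Mh\bigr)\quad\text{on }U.$$
We use $M=1$ for the $\mathcal B$ part of $T^j_k$ and $M=6$ for $L^j_k$. By \eqref{LP}, it suffices to bound the $[s+1/2]$ norms of the two sequences
$$G_j'=1_{U_j}\delta\,\nabla\bigl(\gamma\wedge\mathcal B(\theta_jf_j)\bigr),\qquad G_j=1_{U_j}\delta^6\nabla^6(\gamma\wedge L_k^jf_j).$$

Split the kernel of $\mathcal B$ smoothly at $|w|=\delta$. Let the derivative fall on $\theta_jf_j$ in the inner part and on the kernel in the outer part. This gives
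$$\|G'_j\|_{L^p}\le C\delta\bigl(\delta\|\nabla(\theta_jf_j)\|_{L^p}+(1+j)\|\theta_jf_j\|_{L^p}\bigr)\le C(1+j)\delta^{s+1}.$$
Hence $\|(G'_j)\|_{[s+1/2]}\le C\sum(1+j)2^{-j/2}<\infty$.

By Lemma~\ref{kernel},
\begin{equation}\label{Gj}
\|2^j\rho\,G_j\|_{L^p}\le C2^{-j/2}\|f_j\|_{L^p(\Sigma_j)}.
\end{equation}
Since $2^j|\rho|>4$ on $U_j$, this settles the case $p=\infty$. Let $1<p<\infty$, with conjugate exponent $p'$. For each $z$, the sum of $(2^j|\rho(z)|)^{-p'}$ over those $j$ for which $z\in U_j$ is bounded by a constant. H\"older's inequality yields
$$\Bigl(\sum_j2^{j(s+1/2)}|G_j|\Bigr)^p\le C\sum_j\bigl|2^{j(s+1/2)}2^j\rho\,G_j\bigr|^p.$$
Integrate this inequality and use \eqref{Gj}, the bounded overlap of the layers, and \eqref{fj}:
$$\|(G_j)\|^p_{[s+1/2]}\le C\sum_j\int_{\Sigma_j}|2^{js}f_j|^p\le3C\int\sup_j|2^{js}f_j|^p\le C'.\qedhere$$
\end{proof}

\section{Proof of Theorem~\ref{main} via Fredholm theory and bumping}\label{sec5}

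We say that an operator has \emph{order $m$} if it maps $A^s(D)$ boundedly into $A^{s-m}(D)$ for every $s$ and every scale. It is \emph{smoothing} if it has order $m$ for all $m$. By Propositions~\ref{param} and \ref{half},
\begin{equation}\label{IK}
I-K=\db T+S\db\quad\text{on }\E_q,
\end{equation}
with $T,S,K$ of order $-1/2$. In particular, $K$ preserves $\db$-closed forms. Steps 1--3 below are a variant of the functional analytic method of \cite{GS2}, which goes back to Leiterer and Polyakov.

\medskip\noindent\emph{Step 1. Inverting $I-K$.}
The operator $K$ is compact on $L^2$. Let $P$ be its Riesz projection at the point $1$, with finite dimensional range $\mathcal N$. Let $G$ vanish on $\mathcal N$ and invert $I-K$ on $\ker P$, so that
$$G(I-K)=(I-K)G=I-P.$$
By Runge's theorem, $P$ and $G$ are norm limits of polynomials in $K$. They therefore preserve closed $L^2$ forms. Since $K$ is invertible on $\mathcal N$, for every $l$ we have
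$$P=K^l(K|_{\mathcal N})^{-2l}PK^l,\qquad G=\sum_{i=0}^{2l-1}K^i(I-P)+K^lGK^l.$$
Given $A^s$, the Sobolev embeddings show that $K^l$ maps $A^s$ into $L^2$ and $L^2$ into $A^s$ when $l$ is large. Hence $\mathcal N\subset C^\infty(\ov D)$, and the two formulas extend $P$ and $G$ to $\E_q$. The extensions preserve closed forms, $P$ is smoothing, and $G-I$ has order $-1/2$. The identities above persist by density.

\medskip\noindent\emph{Step 2. Closed forms.}
If $\db f=0$, then $Gf$ is closed and \eqref{IK} gives
\begin{equation}\label{closed0}
f=\db TGf+Pf.
\end{equation}
Let $\mathcal N_0=\mathcal N\cap\db C^\infty_{(0,q-1)}(\ov D,V)$. For smooth $u$, \eqref{closed0} shows that $P\db u=\db(u-TG\db u)\in\mathcal N_0$. By density, $P\db u\in\mathcal N_0$ for all $u\in\E_{q-1}$. Choose a decomposition
$$\mathcal N=\mathcal N_0\oplus\mathcal H\oplus\mathcal N_1,\qquad\mathcal N\cap\ker\db=\mathcal N_0\oplus\mathcal H.$$
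Let $\Pi_0$ and $\Pi$ be $P$ followed by the projections onto $\mathcal N_0$ and $\mathcal H$. Choose a linear map $J\colon\mathcal N_0\to C^\infty_{(0,q-1)}(\ov D,V)$ with $\db J=I$. Then $R=TG+J\Pi_0$ has order $-1/2$, and
\begin{equation}\label{closed}
f=\db Rf+\Pi f\quad\text{if }\db f=0,\qquad\quad\Pi\db=0\quad\text{on }\E_{q-1}.
\end{equation}

\medskip\noindent\emph{Step 3. General forms.}
Applying $G$ to \eqref{IK} gives $f=G\db Tf+GS\db f+Pf$. The first term is closed, so
$$\db Pf=(I-\db GS)\db f.$$
As $\db\mathcal N$ has finite dimension, pairing with finitely many test forms on $D$ yields a smoothing operator $Q\colon\E_{q+1}\to\mathcal N$ such that $\db Q=I$ on $\db\mathcal N$. Put $S'=GS+Q(I-\db GS)$. Then $\db S'\db f=\db f$, and $S-S'$ has order $-1$. Consequently
$$Wf:=f-\db Tf-S'\db f=Kf+(S-S')\db f$$
is closed, and $W$ has order $0$. By \eqref{closed},
$$Wf=\db RWf+\Pi f-\Pi S'\db f.$$
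This is \eqref{hf} with
$$H_q=T+RW,\qquad H_{q+1}=(I-\Pi)S'.$$
Both operators have order $-1/2$, which proves $(a)$.

\medskip\noindent\emph{Step 4. Identification of $\ker\Pi$.}
By \eqref{closed}, a closed $f\in\E_q$ has $\Pi f=0$ exactly when $f\in\db\E_{q-1}$. To obtain $(b)$ we must pass from an arbitrary solution on $D$ to an extendible one.

\begin{lemma}\label{transl}
If $f\in\E_q$ is $\db$-closed and vanishes outside the ball $\ov B_{r_0}$ of a cone chart, then $f\in\db\E_{q-1}$.
\end{lemma}

\begin{proof}
Let $e=(e_1,\dots,e_n)$ be an interior point of $\Gamma$. The set of $\lambda\in\cc$ for which $\lambda e$ is interior to $\Gamma$ is an open convex sector. For such $\lambda$ put $f^\lambda(z)=f(z+\lambda e)$ on $U$. By \eqref{supp}, $f^\lambda$ vanishes outside $\ov B_{r/2}$, and it vanishes identically for large $|\lambda|$. Extend it by zero to a closed form on $D$.

If $f\in H^s$, then $\lambda\mapsto f^\lambda$ is $C^1$ with values in $H^{s-1}(D)$, and $f^\lambda\to f$ as $\lambda\to0$. Let $\iota$ be the contraction with $\sum\ov e_k\,\pd/\pd\ov z_k$. Since $f^\lambda$ is closed,
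$$\frac{\pd f^\lambda}{\pd\ov\lambda}=\sum\ov e_k\frac{\pd f^\lambda}{\pd\ov z_k}=\db(\iota f^\lambda).$$
As $\Pi\db=0$, the function $\lambda\mapsto\Pi f^\lambda$ is holomorphic on the sector. It vanishes for large $|\lambda|$, hence everywhere. Thus $\Pi f=0$.
\end{proof}

We finish with Grauert's bumping method. Let $\rho$ be a global $C^2$ defining function of $D$, and cover $\pd D$ by the balls $B_{r_0}$ of finitely many cone charts built from $\rho$. Choose smooth functions $\chi_1,\dots,\chi_m\ge0$, each supported in one of these balls, with $\sum\chi_i>0$ on $\pd D$. For small $\epsilon>0$ the sets
$$D^k=\Bigl\{\rho+\epsilon\sum_{i>k}\chi_i<0\Bigr\},\qquad0\le k\le m,$$
satisfy the condition $a_q$, so Steps 1--3 apply to each of them. We have $D^0\Subset D=D^m$ and $D^k\setminus D^{k-1}\subset\supp\chi_k$. Lemma~\ref{transl} holds on $D^k$ with the same balls. Indeed, its proof uses only \eqref{supp} and $U+\Gamma\subset U$, and both persist when $\rho$ is increased by a function that is small in $C^1$.

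Let $f\in\E_q$ be $\db$ of a current on $D$. Then $f$ has an extendible solution on $D^0$. Suppose that it has one on $D^{k-1}$, and let $u$ be an extension of this solution to $X$. On $D^k$ the closed form $f-\db u$ is supported in $\supp\chi_k$. By Lemma~\ref{transl}, $f$ has an extendible solution on $D^k$. For $k=m$ we obtain $\Pi f=0$. The proof of Theorem~\ref{main} is complete. \qed

\section{Proof of Theorem~\ref{sharp} via test forms}\label{sec6}

We use Gaussian forms of the kind that appear in H\"ormander's necessary condition for the basic $L^2$ estimate \cite{Ho}. Near a boundary point, a polynomial change of coordinates gives $D$ the form
$$\rho_0+o(|z|^2)<0,\qquad\rho_0=-y+\sum_{j<n}\mu_j|z_j|^2,\qquad z_n=x+iy,$$
where $\mu_1\le\dots\le\mu_{n-1}$ are the Levi eigenvalues. Put
$$Q=\sum_{q<j<n}\mu_j|z_j|^2-\sum_{j\le q}\mu_j|z_j|^2.$$
If the condition $a_q$ fails at this point, then $\mu_j\le0$ for $j\le q$ and $\mu_j\ge0$ for $j>q$, so that $Q=\sum|\mu_j||z_j|^2$. In this case we let $N\ge1$ be arbitrary. Otherwise we take $N=1$. In what follows $\lambda$ is large in terms of $N$, and the constants do not depend on $N$ or $\lambda$.

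Let $\kappa(z)=\kappa_0(\lambda^{1/2}z/N)$, where $\kappa_0\in C_0^\infty(B_1)$ is real and equals $1$ on $B_{1/2}$. Take $a\in C_0^\infty((-2,-1))$ with $a\ge0$ and $a\not\equiv0$. Let $b$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Define
\begin{align*}
f^0&=e^{\lambda(ix+\rho_0-Q)}\,d\ov z_1\wedge\dots\wedge d\ov z_q,\\
\xi^0&=a(\lambda\rho_0)\,e^{\lambda(-ix-\rho_0-Q)}\,\db\rho_0\wedge d\ov z_{q+1}\wedge\dots\wedge d\ov z_{n-1}\wedge dz_1\wedge\dots\wedge dz_n.
\end{align*}
The two exponents equal
$$i\lambda z_n+2\lambda\sum_{j\le q}\mu_j|z_j|^2\quad\text{and}\quad-i\lambda z_n-2\lambda\sum_{q<j<n}\mu_j|z_j|^2,$$
so both forms are $\db$-closed. Put $f=\kappa\,b(\lambda\rho_0)f^0$ and $\xi=\kappa\xi^0$, tensored with local holomorphic sections of $V$ and $V^*$ whose pairing is $1$.

On $\supp\kappa$ the error $o(|z|^2)$ is $o(1/\lambda)$. Therefore $\xi$ has compact support in $D$, and on $D$ we have
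$$\db f=f':=b(\lambda\rho_0)\db\kappa\wedge f^0,\qquad\db\xi=\db\kappa\wedge\xi^0.$$
Let $v=N^d\lambda^{-n-1/2}$, where $d=1+2\#\{j\colon\mu_j=0\}$. Since $|\pd\rho_0/\pd\ov z_n|=1/2$,
\begin{equation}\label{lower}
\Bigl|\int_Df\wedge\xi\Bigr|=c\int\kappa^2a(\lambda\rho_0)e^{-2\lambda Q}\,dV\ge c'v.
\end{equation}

Each coefficient $g$ of $f$, $\xi$, $N\lambda^{-1/2}f'$ or $N\lambda^{-1/2}\db\xi$ has the form $e^{\pm i\lambda x}h$, where $h$ depends on $x$ only through $\kappa$. The function $h$ is supported in $\supp\kappa$ and satisfies
$$|\nabla^\ell\pd_x^kh|\le C\lambda^{\ell+k/2}e^{-\lambda|\rho_0|-\lambda Q}.$$
Hence $\|\nabla^\ell\pd_x^kh\|_{L^p}\le C\lambda^{\ell+k/2}v^{1/p}$ for $1\le p\le\infty$. (When $N=1$, $\lambda Q$ is bounded on $\supp\kappa$, so the sign of $Q$ does not matter.) Use derivatives of $g$ when $2^l\ge\lambda$, and integration by parts in $x$ when $2^l<\lambda$. For every $L$ this gives
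$$\|\Delta_lg\|_{L^p}\le C_L\min(2^l/\lambda,\lambda/2^l)^Lv^{1/p}.$$
Thus $\|g\|_{B^t_{p,1}}\le C\lambda^tv^{1/p}$ for all $t\in\rr$ and $1\le p\le\infty$.

The norm of $B^s_{p,1}$ dominates that of $A^s$, and $B^{-s-\sigma}_{p',1}$ pairs boundedly with $A^{s+\sigma}$. The hypothesis of the theorem now gives
\begin{align*}
\Bigl|\int_Df\wedge\xi\Bigr|&\le\Bigl|\int_DTf\wedge\db\xi\Bigr|+\Bigl|\int_D(S\db f+Kf)\wedge\xi\Bigr|\\
&\le C\lambda^{-\sigma}\bigl(\lambda^{1/2}/N+1\bigr)v.
\end{align*}
By \eqref{lower}, we get $1\le C(\lambda^{1/2-\sigma}/N+\lambda^{-\sigma})$. Taking $N=1$ and $\lambda\to\infty$ shows that $\sigma=1/2$. If the condition $a_q$ failed at the chosen point, letting $\lambda\to\infty$ and then $N\to\infty$ would give a contradiction. \qed

\section{Proof of Theorem~\ref{lip} via weighted estimates}\label{sec7}

In this section $A^s=H^s$, and $\|\cdot\|_s$ is its norm. Fix a smooth strictly plurisubharmonic function $\varphi$ on $X$, the K\"ahler metric $i\pd\db\varphi$, and a hermitian metric on $V$. Put $m=e^{-t\varphi}$. We use H\"ormander's theorem \cite{Ho} in its vector bundle form \cite[Ch.~VIII, Thm.~6.1]{De}, applied to $V$ tensored with the anticanonical bundle. For large $t$ and $k\ge1$, it provides for each closed $F\in L^2_{(0,k)}(D,V)$ a solution of $\db u=F$ with
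$$\|mu\|_0\le Ct^{-1/2}\|mF\|_0,$$
where $C$ is independent of $t$.

For arbitrary $F\in L^2_{(0,k)}(D,V)$, let $L_kF$ be the minimal solution for the orthogonal projection of $F$ onto the closed forms, both taken in the norm $\|m\cdot\|_0$. Then
\begin{equation}\label{hor}
\|mL_kF\|_0\le Ct^{-1/2}\|mF\|_0.
\end{equation}
If $F$ is a $(0,q)$ form with $F,\db F\in L^2$, then $F-L_{q+1}\db F$ is the projection of $F$. Hence $F=\db L_qF+L_{q+1}\db F$.

Thus \eqref{onescale} holds in every cone chart with $T^j_k=L_k$ for all $j$, the form $F$ being extended by zero to $D$. By \eqref{LP} and the $L^2$ boundedness of $L_k$, the series \eqref{calT} converge and define bounded operators on each $H^s$. Proposition~\ref{param} gives \eqref{IK}, where now $T,S,K$ depend on $t$ and are bounded on every $H^s(D)$.

\begin{lemma}\label{small}
For each $s\in\rr$ there is a constant $C_s$, independent of $t$, such that
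$$\|mKf\|_s\le C_st^{-1/2}\|mf\|_s+C_{s,t}\|f\|_{s-1}.$$
\end{lemma}

\begin{proof}
The interior terms of $K$ gain one derivative and contribute only to the last term. Consider a boundary term $\alpha\wedge\mathcal T_k^\gamma(\beta\wedge f)$. In its chart, replace $m$ by a function in $C_0^\infty(\cc^n)$ that agrees with it on $B_r$.

Let $(\psi_j)$ be any dyadic family and write $\langle\xi\rangle=1+|\xi|$. We have $\sum_j4^{js}|\nabla\hat\psi_j(\xi)|^2\le C\langle\xi\rangle^{2s-2}$. By the mean value inequality,
$$\Bigl(\sum_j4^{js}|\hat\psi_j(\xi)-\hat\psi_j(\eta)|^2\Bigr)^{1/2}\le C\langle\xi-\eta\rangle^{1+|s-1|}\langle\eta\rangle^{s-1}.$$
The Fourier transform of the commutator $[m,\psi_j*]h$ is a constant times
$$\int\hat m(\xi-\eta)\bigl(\hat\psi_j(\eta)-\hat\psi_j(\xi)\bigr)\hat h(\eta)\,d\eta.$$
The inequalities of Minkowski and Young now give the first of the estimates
\begin{equation}\label{comm}
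\begin{gathered}
\|([m,\psi_j*]h)\|_{[s]}\le C_{s,t}\|h\|_{s-1},\\
\Bigl\|\sum_j[m,\phi_j*]g_j\Bigr\|_s\le C_{s,t}\|(g_j)\|_{[s-1]}.
\end{gathered}
\end{equation}
The second is dual to the first, taken with $1-s$ in place of $s$ and with the family $\phi_j(-\cdot)$.

Take $h=\beta\wedge m^{-1}E(mf)$, which extends $\beta\wedge f$ from $U$ to $\cc^n$. It satisfies
$$\|mh\|_s\le C_s\|mf\|_s,\qquad\|h\|_{s-1}\le C_{s,t}\|f\|_{s-1}.$$
For $g_j=1_{U_j}\gamma\wedge L_k\bigl((\psi_j*h)|_U\bigr)$, \eqref{hor} gives
$$\|mg_j\|_0\le Ct^{-1/2}\|m(\psi_j*h)\|_0,\qquad\|g_j\|_0\le C_t\|\psi_j*h\|_0.$$
Using \eqref{LP} and \eqref{comm} twice, we obtain
\begin{align*}
\Bigl\|m\sum_j\phi_j*g_j\Bigr\|_s&\le C_s\|(mg_j)\|_{[s]}+C_{s,t}\|(g_j)\|_{[s-1]}\\
&\le C_st^{-1/2}\|mh\|_s+C_{s,t}\|h\|_{s-1}.
\end{align*}
Since $\alpha$ does not depend on $t$, the lemma follows.
\end{proof}

Let $Z^s=H^s_{(0,q)}(D,V)\cap\ker\db$. The next proposition contains the first assertion of Theorem~\ref{lip}.

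\begin{prop}\label{finite}
For each finite set $\mathcal S\subset\rr$ there is a linear $\db$-solution operator $R$ that is bounded from $Z^s$ into $H^s_{(0,q-1)}(D,V)$ for all $s\in\mathcal S$.
\end{prop}

\begin{proof}
We may assume that $-1,0\in\mathcal S$. Fix $t$ so large that $C_st^{-1/2}\le1/2$ for all $s\in\mathcal S$. By Lemma~\ref{small},
$$\|mf\|_s\le2\|m(I-\tau K)f\|_s+C\|f\|_{s-1},\qquad0\le\tau\le1,\quad s\in\mathcal S.$$
The inclusion $H^s(D)\subset H^{s-1}(D)$ is compact. Hence $I-\tau K$ has finite dimensional kernel and closed range, both on $H^s$ and on the closed invariant subspace $Z^s$. By the homotopy invariance of the index, $\mathcal A:=I-K$ is Fredholm of index zero on both spaces. Note that $\mathcal A=\db T$ on $Z^s$.

Let $s<s'$ be in $\mathcal S$. The natural map $H^{s'}/\mathcal AH^{s'}\to H^s/\mathcal AH^s$ is onto by density, and the kernel of $\mathcal A$ in $H^{s'}$ is contained in its kernel in $H^s$. As both indices are zero, the map is bijective and the two kernels coincide. Consequently
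\begin{equation}\label{reg}
g\in H^s,\quad\mathcal Ag\in H^{s'}\quad\Longrightarrow\quad g\in H^{s'}.
\end{equation}

Let $b=\max\mathcal S$ and let $\mathcal F$ be a complement of $\mathcal AZ^b$ in $Z^b$. For $s\in\mathcal S$ we have $\mathcal F\cap\mathcal AZ^s=0$ by \eqref{reg}. The codimension of $\mathcal AZ^s$ in $Z^s$ is $\dim(Z^s\cap\ker\mathcal A)$, which does not depend on $s\in\mathcal S$. Hence
$$Z^s=\mathcal AZ^s\oplus\mathcal F,\qquad s\in\mathcal S.$$
Let $\pi$ be the corresponding bounded projection onto $\mathcal F$.

For smooth $u$ we have $\db u=\db Tg+\pi\db u$ with $g\in Z^b$. Thus $\pi\db u$ lies in the finite dimensional space $\mathcal F\cap\db H^b$. By H\"ormander's theorem, each $e\in\mathcal F$ equals $\db u$ with $u\in L^2$. Approximate $u$ in $L^2$ by smooth forms $u_\nu$. Then $\db u_\nu\to e$ in $Z^{-1}$, so $e=\lim\pi\db u_\nu\in\mathcal F\cap\db H^b$. There is therefore a linear map $J\colon\mathcal F\to H^b$ with $\db J=I$.

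With $a=\min\mathcal S$, choose a bounded right inverse $G\colon\mathcal AZ^a\to Z^a$ of $\mathcal A$. By \eqref{reg} and the closed graph theorem, $G$ is bounded from $\mathcal AZ^s$ into $Z^s$ for each $s\in\mathcal S$. We can take $R=TG(I-\pi)+J\pi$.
\end{proof}

Finally, let $f$ be closed and smooth on $\ov D$. We conclude with a Mittag-Leffler argument, as in \cite{Ko}. Suppose that $u_k\in H^k$ solves $\db u_k=f$; such a solution exists for $k=1$. Let $R$ be given by Proposition~\ref{finite} for $\mathcal S=\{k-1,k+1\}$. For a smooth form $v$, put
$$u_{k+1}=v+R(f-\db v)\in H^{k+1}.$$
Then $\db u_{k+1}=f$. Since $f-\db v=\db(u_k-v)$,
$$\|u_{k+1}-u_k\|_{k-1}\le C_k\|v-u_k\|_k.$$
We choose $v$ so that the right-hand side is less than $2^{-k}$. The sequence $u_k$ then converges in every $H^s(D)$, and its limit is a solution in $C^\infty(\ov D)$. This completes the proof of Theorem~\ref{lip}. \qed

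\end{document}
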